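\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\bJ}{\mathbf J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hgt}{hgt}

\begin{document}

\title{The height of the 3D Ising interface above a hard floor}
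\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the height of the low temperature 3D Ising interface above a hard floor of side length $n$. It is rigid at $\lfloor m^{-1}\log n\rfloor$ or at the preceding integer, where $m$ is the inverse correlation length of the bulk. This disproves, for the Ising model, a conjecture of Chen, Gheissari and Lubetzky, whose predicted height is larger by a multiple of $\log n$. The same asymptotics hold throughout the complete wetting regime above the wetting point. We also prove the lower bound $(1-o(1))m^{-1}\log n$ at every subcritical temperature and in every dimension $d\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda_n=\{1,\ldots,n\}^2$ and $V_n=\Lambda_n\times\{1,2,\ldots\}$. The Ising model above a wall of strength $\eta\ge0$ is the distribution
\begin{equation}\label{eq:measure}
\mu_n^\eta(\sigma)\propto\exp\Big(-\beta\sum_{x\sim y}\mathbf 1_{\sigma_x\ne\sigma_y}-\beta\eta\sum_{x:\,x_3=1}\mathbf 1_{\sigma_x=-1}\Big)\,,\qquad \sigma:V_n\to\{\pm1\}\,.
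\end{equation}
The first sum is over the edges of the half-space $\{x_3\ge1\}$ that meet $V_n$. Spins in this half-space outside $V_n$ are minus, and spins with $x_3\le0$ are regarded as plus. (Measures in infinite cylinders are always limits of those in truncated cylinders.) The case $\eta=1$ is a \emph{hard floor} of plus spins. The faces separating opposite spins have one unbounded connected component, the \emph{interface} $\cI$, which lies on top of a film of the plus phase. For $x\in\Lambda_n$ we write $\hgt(x)=k$ if $\cI$ has exactly one horizontal face above $x$, and this face is between the layers $\{x_3=k\}$ and $\{x_3=k+1\}$.

The thickness of the film is well understood in the Solid-On-Solid (SOS) approximation. Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF} found its order, $\log n$. Caputo, Lubetzky, Martinelli, Sly and Toninelli~\cite{CLMST14,CLMST16} showed that the surface concentrates on the height $\lfloor\frac1{4\beta}\log n\rfloor$ and the one below it; see~\cite{CHKS} for the fluctuations of its level lines. A pinning potential produces a wetting transition~\cite{Chalker,Lacoin}. Feldheim and Yang~\cite{FY} proved that the constant $\frac1{4\beta}$ persists up to the transition, and Chen, Gheissari and Lubetzky~\cite{CGLwet} proved that it drops to $\frac1{6\beta}$ at the transition itself. In all these results the constant is read off from the energy of a downward spike.

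Much less is known for the Ising model. Let $\mu_n^{\eta,+}$ be the measure~\eqref{eq:measure} with plus spins outside $V_n$, let $R_n(\eta)$ be the ratio of the partition functions of $\mu_n^\eta$ and $\mu_n^{\eta,+}$, and set
\[
\tau(\eta)=-\lim_{n\to\infty}n^{-2}\log R_n(\eta)\,,\qquad \eta_w=\min\{\eta\ge0:\tau(\eta)=\tau(1)\}\,.
\]
Fr\"ohlich and Pfister~\cite{FP} showed that $\tau$ is continuous and nondecreasing, and that $\eta_w$ is the wetting point, beyond which the thickness of the film diverges. Entropic repulsion and layering were later studied perturbatively in~\cite{HZ,Basuev}. Gheissari and Lubetzky~\cite{GL} determined the height of an interface that is conditioned to stay above a plane, with no actual floor present. For the hard floor the best result is due to Chen, Gheissari and Lubetzky~\cite{CGLfloor}, and it covers the Potts model as well. They placed the low temperature interface between $c\log n$ and $\lfloor\xi^{-1}\log n\rfloor$, and conjectured that the upper bound is sharp. In the Ising case $\xi$ is the rate for a spike of minus spins in the infinite volume plus state $\mu^+$:
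\[
\xi=-\lim_{k\to\infty}\tfrac1k\log\mu^+\big(\text{a path of minus spins joins $0$ to }\{x_3=k\}\big)\,.
\]

Effective interface theories~\cite{BHL,Dietrich} use a different scale, namely the bulk correlation length. Write $\Cov^+$ for covariance under $\mu^+$, and let
\[
m=-\lim_{k\to\infty}\tfrac1k\log\Cov^+(\sigma_0,\sigma_{ke_3})\,,\qquad h_n^*=\lfloor m^{-1}\log n\rfloor\,.
\]
The limit exists by Graham's inequality~\cite{Graham},
\begin{equation}\label{eq:graham}
\Cov^+(\sigma_x,\sigma_z)\ge\Cov^+(\sigma_x,\sigma_y)\Cov^+(\sigma_y,\sigma_z)\,,
\end{equation}
and it is positive for all $\beta>\beta_c$ by~\cite{DGR}. We show that $m$ is the correct rate and that it differs from $\xi$. Below, w.h.p.\ means with probability tending to $1$ as $n\to\infty$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every large $\beta$, w.h.p.\ under $\mu_n^1$,
\[
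\big|\{x\in\Lambda_n:\hgt(x)\in\{h_n^*-1,h_n^*\}\}\big|\ge\Big(1-\frac C\beta\Big)n^2\,.
\]
Moreover, $m=4\beta+O(e^{-\beta})$ and $m\ge\xi+\frac12e^{-2\beta}$.
\end{theorem}

So the interface is below the height conjectured in~\cite{CGLfloor} by a positive multiple of $\log n$. The leading order is the same for every wall above the wetting point; this is the Ising counterpart of~\cite{FY}.

\begin{theorem}\label{thm:wet}
Let $\beta$ be large and $\eta_w<\eta\le1$. Then w.h.p.\ under $\mu_n^\eta$, for all but $\frac C\beta n^2$ sites $x\in\Lambda_n$, every horizontal face of $\cI$ above $x$ has height between $h_n^*-\log\log n$ and $h_n^*+\frac12$.
\end{theorem}

To leading order, the lower bound needs no expansion. In the next statement $\Lambda_n=\{1,\ldots,n\}^{d-1}$, the last coordinate is the vertical one, and $s_\beta=\mu^+(\sigma_0)$.

\begin{theorem}\label{thm:all}
Let $d\ge3$, $\beta>\beta_c(d)$ and $0<\theta<1$. Then w.h.p.\ under $\mu_n^1$, every layer $k\le(1-\theta)m^{-1}\log n$ of $V_n$ has average magnetization at least $s_\beta-\theta$.
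\end{theorem}

\begin{remark}
If the fractional part of $m^{-1}\log n$ is at least $0.51$, then Theorem~\ref{thm:main} holds with the single height $h_n^*$ (see Proposition~\ref{prop:lower}). The theorem also holds in the $n\times n\times n$ box used in~\cite{CGLfloor} (see Remark~\ref{rem:cube}). We define $\xi$ using nearest-neighbor paths; allowing diagonal steps can only decrease it.
\end{remark}

\begin{remark}
We do not treat the Potts model, or the point $\eta=\eta_w$ itself. By analogy with~\cite{CGLwet}, we expect the height at $\eta_w$ to be governed by a second bulk mass close to $6\beta$. The upper bounds are proved only for large $\beta$.
\end{remark}

Here is why $m$ appears rather than $\xi$. An interface at height $k$ sends spikes down to the floor with density about $e^{-\xi k}$, and forbidding them creates a repulsion. But the floor and the interface both suppress bubbles in the film, and this creates an attraction that is not of smaller order. To see what is left, compare the system with an independent copy that has no interface. The interface is felt at the floor only if the copies disagree along a path from one to the other, and each edge of that path transmits the influence with probability $1-e^{-2\beta}$. The same paths represent the truncated two-point function, and the extra factor per edge is what makes $m$ larger than $\xi$. The net cost of staying at height $k$ is therefore of order $n^2e^{-m(k+1)}$. It balances the cost $4\beta n$ of one more layer at $k=h_n^*-1$ or $k=h_n^*$.

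For the upper bound we turn this picture into a renewal structure. For the lower bound we cannot assume that the interface is flat, and we use two Harnack-type inequalities instead (Lemma~\ref{lem:harnack}). They say that any loss of magnetization at height $k$ is felt at the floor at least as strongly as linear response in the plus phase predicts.

Several tools are borrowed. The two-copy representation is that of Chayes, Machta and Redner~\cite{CMR}, and Bricmont and Fr\"ohlich~\cite{BF} analyzed truncated correlations through tubes in two copies. The decomposition of the interface is Dobrushin's~\cite{Dob}, with aggregates as in~\cite{HKZ}. The device that makes cluster weights positive is standard for planar interfaces (see~\cite{IST}). Differentiating $R_n$ in $\eta$ goes back to~\cite{FP}.

\medskip
We end the introduction with notation and two preliminary facts. Constants $C,c>0$ are absolute and may change from line to line. We write $\eps=Ce^{-\beta}$ with the same convention, and $n$ is always large in terms of $\beta$. Sites are identified with closed unit cubes, and two sites are $*$-adjacent if their cubes meet. A set of faces is connected if its union is. Let $\cV^+$ be the set of plus sites joined to $\{x_3\le0\}$ by a $*$-path of plus sites. Let $\cV^-$ be the set of minus sites joined to the minus boundary by a $*$-path of minus sites. Touching faces have equal or $*$-adjacent plus cubes, and likewise for minus cubes. Hence
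\begin{equation}\label{eq:sandwich}
\text{every face of $\cI$ separates a site of $\cV^+$ from a site of $\cV^-$.}
\end{equation}

The first fact is a case of Lebowitz's inequalities for duplicated systems~\cite{Leb}. We include a proof.

\begin{lemma}\label{lem:cov}
Consider a ferromagnetic Ising model on a finite set $V$, with two external fields $g,g'$ such that $|g'|\le g$ pointwise. Then $\Cov_{g'}(\sigma_x,\sigma_y)\ge\Cov_g(\sigma_x,\sigma_y)$ for all $x,y$.
\end{lemma}

\begin{proof}
Let $Z_g(U)$ be the partition function of the model restricted to $U$. For $g\ge0$, the switching lemma~\cite{Aiz} writes $Z_g(V)^2\Cov_g(\sigma_x,\sigma_y)$ as the weight of pairs of currents with sources $\{x,y\}$ and $\emptyset$ in which $x$ is not connected to the ghost. Summing according to the cluster $U$ of $x$ gives
\[
Z_g(V)^2\Cov_g(\sigma_x,\sigma_y)=\sum_{U\ni x,y}c_{xy}(U)\,Z_g(V\setminus U)^2\,,
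\]
where $c_{xy}(U)\ge0$ does not depend on $g$. Both sides are entire in $g$, so the identity holds for every real field. Summing over the spins in $U$ gives $Z_g(V)/Z_g(V\setminus U)=\sum_Aa_A(g)\langle\sigma_A\rangle_{g,V\setminus U}$, where each $a_A$ is a power series in $g$ with nonnegative coefficients. Ginibre's inequality~\cite{Gin} gives $|\langle\sigma_A\rangle_{g'}|\le\langle\sigma_A\rangle_g$, so this ratio is no larger for $g'$ than for $g$.
\end{proof}

Boundary conditions are fields, and conditioning a spin to be plus is an infinite field, so the lemma applies to both.

For the second fact, let $\sigma,\sigma'$ be independent Ising configurations in one domain, with the boundary condition of $\sigma$ at least that of $\sigma'$. Let $\partial$ be the set of boundary sites where these differ. Declare each edge \emph{open} independently with probability $p=1-e^{-2\beta}$. Write $x\leftrightarrow y$ if there is an open path from $x$ to $y$ along which both $\sigma$ and $\sigma'$ are constant.

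\begin{observation}\label{obs:two}
We have $\E\sigma_x-\E\sigma'_x=2\P(x\leftrightarrow\partial)$. If $\partial=\emptyset$, then $\Cov(\sigma_x,\sigma_y)=2\P(x\leftrightarrow y,\ \sigma_x\ne\sigma'_x)$.
\end{observation}

Indeed, condition on the set where $\sigma\ne\sigma'$ and on the spins outside it. On that set $\frac12(\sigma-\sigma')$ is an Ising model at inverse temperature $2\beta$, with no field and with plus spins on $\partial$. The open edges give its Edwards--Sokal coupling.

\section{Upper bound}

The aim of this section is the following bound.

\begin{prop}\label{prop:upper}
There is an absolute constant $C$ such that, for all large $\beta$, with $\mu_n^1$-probability at least $1-e^{-n}$, at most $\frac C\beta n^2$ columns contain a site of $\cV^+$ above layer $h_n^*$.
\end{prop}

We will raise the boundary condition to height $h_n^*$ and show that removing the floor then changes probabilities by a factor of at most $e^{Cn}$. This requires the exact rate at which a free interface is felt below it.

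\subsection{Decorated contours}

Take two independent copies $\sigma,\sigma'$ with plus boundary conditions in $V$, where $V$ is a box, the cylinder $\Lambda_n\times\Z$, or $\Z^3$. A \emph{contour} is a pair $\Gamma=(\gamma,\gamma')$ of sets of faces such that each bounds a finite set of cubes and $\gamma\cup\gamma'$ is connected. Put $\|\Gamma\|=|\gamma|+|\gamma'|$. We say that $\Gamma$ \emph{encloses} the sites lying in bounded components of the complement of $\gamma\cup\gamma'$.

The faces across which $\sigma$ or $\sigma'$ changes sign split into contours, with $\gamma$ recording $\sigma$ and $\gamma'$ recording $\sigma'$. These contours form a hard-core gas in the closure $\bar V$, with activities $e^{-\beta\|\Gamma\|}$. By the cluster expansion~\cite{KP},
\[
\P(\Gamma\text{ is present})=\exp\Big(-\beta\|\Gamma\|-\sum_{K\text{ touching }\Gamma}\Phi_V(K)\Big)\,.
\]
Here the \emph{clusters} $K$ are the finite connected sets of faces, and $|\Phi_V(K)|\le\psi(K):=e^{-(\beta-C_0)|K|}$ for an absolute constant $C_0$. If $K\subset\bar V$, then $\Phi_V(K)$ is translation invariant and independent of $V$. Otherwise it vanishes.

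Let $\kappa=O(e^{-\beta})$ be the sum of $\psi(K)$ over all clusters touching a fixed face; by symmetry it is the same for all faces. Let $N(K,\Gamma)$ be the number of faces of $\gamma\cup\gamma'$ that touch $K$. For $K$ touching $\Gamma$, set
\[
f(K,\Gamma)=\exp\big(\psi(K)N(K,\Gamma)-\Phi_V(K)\big)-1\in[0,\eps^{|K|}]\,.
\]
Expanding the product of the factors $1+f$ gives
\begin{equation}\label{eq:weights}
\P(\Gamma\text{ is present})=\sum_{\cK}w(\Gamma,\cK)\,,\qquad w(\Gamma,\cK)=e^{-\beta\|\Gamma\|-\kappa|\gamma\cup\gamma'|}\prod_{K\in\cK}f(K,\Gamma)\ge0\,,
\end{equation}
where $\cK$ runs over finite sets of clusters touching $\Gamma$. We call $(\Gamma,\cK)$ a \emph{decorated contour}, of \emph{size} $\|\Gamma\|+\sum_{K\in\cK}|K|$. Two properties will be used throughout.
\begin{enumerate}
\item[(W1)] A decorated contour of size $s$ has weight at most $\eps^s$. At most $C^s$ of them contain a given face or enclose a given site.
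\item[(W2)] The factor $f(K,\Gamma)$ depends only on $K$ and on the faces of $\Gamma$ that touch $K$. For $K\subset\bar V$ it is translation invariant and independent of $V$.
\end{enumerate}
If $\Gamma$ encloses $x$, let $\pi_{xy}(\Gamma)=\P(x\leftrightarrow y\mid\Gamma\text{ is present})$. This involves only the edges and contours inside the bounded component that contains $x$. So it does not depend on $V$, and it vanishes unless $\Gamma$ encloses $y$.

\subsection{Identifying the rate}

A contour that crosses the plane $\{x_3=k\}$ meets it in closed curves, so it has at least four vertical faces in layer $k$. Such a layer is a \emph{neck} of a decorated contour $\Gamma$ if there are exactly four, counting with multiplicity the faces of $\gamma$, $\gamma'$ and all the clusters. These four faces are then the sides of one cube $v$, and they lie either all in $\gamma$ or all in $\gamma'$.

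Cut $\Gamma$ along that plane and close each half with the missing half of the boundary of $v$. This gives an upper decorated contour $\Gamma_+$ and a lower one $\Gamma_-$. Let $w_0=e^{-6(\beta+\kappa)}$ be the weight of a single cube. If $\Gamma$ encloses $x$ and $y$, and $x_3\ge k\ge y_3$, then
\begin{equation}\label{eq:cut}
w(\Gamma)=w(\Gamma_+)\,w(\Gamma_-)/w_0\,,\qquad\pi_{xy}(\Gamma)=\pi_{xv}(\Gamma_+)\,\pi_{vy}(\Gamma_-)\,.
\end{equation}
The first identity follows from (W2): no cluster crosses the plane, and none touches a new cap. The second holds because the path must visit $v$, while no other contour can pass through $v$, so the two halves are independent. Conversely, any two such halves can be glued if their necks lie in the same copy.

A \emph{finger} hanging from $v$ is a decorated contour of the form $\Gamma_-$ whose neck at $v$ lies in $\gamma'$. A \emph{tube} is a finger that is also of the form $\Gamma_+$, at a bottom cube. Using the weights in $\Z^3$, define
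\[
u_l=\frac1{w_0}\sum_{y:\,y_3=-l}\ \sum_{T}w(T)\,\pi_{0y}(T)\,,\qquad b_l=\frac1{w_0}\sum_{y:\,y_3=-l}\ \sum_Fw(F)\,\pi_{0y}(F)\,,
\]
where $T$ runs over tubes from $0$ down to $y$, and $F$ over fingers hanging from $0$. If $\pi_{0y}>0$, then every neck between $0$ and $y$ lies in $\gamma'$. To see this, consider the spins defined by this contour alone. They equal $(+,-)$ along the path and $(+,+)$ in the rest of a neck layer.

\begin{lemma}\label{lem:renewal}
There is $\zeta=(1+O(e^{-\beta}))e^{-4\beta}$ such that $\frac12\zeta^l\le u_l\le\zeta^l$ and $b_l\le C\zeta^l$ for all $l\ge0$.
\end{lemma}

\begin{proof}
For $l\ge1$, let $a_l$ be the part of $u_l$ that comes from tubes with no neck other than their two ends. By~\eqref{eq:cut}, $u_0=1$ and $u_l=\sum_{j=1}^la_ju_{l-j}$. A tube counted in $a_l$ has size at least $10+5(l-1)$, so $a_l\le\eps^{5l-1}$ by (W1). The straight tube of two cubes is the only one of size $10$, and it contributes $pe^{-4(\beta+\kappa)}$. Hence $a_1=(1+O(e^{-\beta}))e^{-4\beta}$.

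It follows that $\sum_la_l\zeta^{-l}=1$ for some $\zeta$ as in the statement, and that $a_l\zeta^{-l}\le\eps^{l-1}$ for $l\ge2$. Now $u_l\zeta^{-l}$ is the probability that the renewal process with step law $(a_l\zeta^{-l})$ visits $l$. It misses $l$ with probability at most $\sum_j(j-1)a_j\zeta^{-j}\le\frac12$.

Next let $e_i$ be $w_0^{-1}$ times the total weight of the pairs $(F,y)$ such that $F$ hangs from $0$, has no neck in layers $-1,\ldots,-i$, and encloses the site $y$ of layer $-i$. Such a finger has size at least $6+5i$, so
\begin{equation}\label{eq:ends}
e_i\le C\eps^{5i}\,.
\end{equation}
Cutting each finger at its lowest neck not below $y$ gives $b_l\le\sum_{i\le l}u_{l-i}e_i\le C\zeta^l$.
\end{proof}

Let $G(k)=\sum_{y:\,y_3=-k}\Cov^+(\sigma_0,\sigma_y)$. Let $\Cov_l^\eta$ denote covariance in the slab $\Lambda_n\times\{1,\ldots,l\}$, with plus spins on the sides and the top, and a wall of strength $\eta$ below. Call a site \emph{inner} if its distance from the sides of the cylinder is at least $\log^2n$.

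\begin{lemma}\label{lem:rate}
For large $\beta$ the following hold.
\begin{enumerate}
\item[(a)] $G(k)\le C\zeta^{k+1}$ for all $k\ge0$.
\item[(b)] If $0\le\eta\le1+1/\beta$, $1\le l\le\log n$ and $y$ is an inner site of layer $l$, then
\[
\sum_{x:\,x_3=1}\Cov_l^\eta(\sigma_x,\sigma_y)\ge ce^{-2\beta}\zeta^l\,.
\]
\item[(c)] $\zeta=e^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\sigma_0\ne\sigma_0'$, then some contour encloses $0$. By Observation~\ref{obs:two} and~\eqref{eq:weights}, $G(k)$ is therefore at most $2\sum_\Gamma\sum_yw(\Gamma)\pi_{0y}(\Gamma)$, with $\Gamma$ running over decorated contours that enclose $0$. Those with no neck in layers $0,\ldots,-k$ contribute at most $\eps^{5(k+1)}$. Cut each of the others at its highest such neck, say in layer $-i$. Exchanging the copies at the price of a factor $2$, we may assume that this neck lies in $\gamma'$. The lower half is then a finger, and the reflection of the upper half is counted by $e_i$. Thus
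\[
G(k)\le\eps^{5(k+1)}+4w_0\sum_{i\le k}e_ib_{k-i}\le C\zeta^{k+1}\,.
\]

(b) By Lemma~\ref{lem:cov} we may assume $\eta\ge1$. Each face on the floor then costs an extra factor $e^{-\beta(\eta-1)}\in[e^{-1},1]$. The expansion~\eqref{eq:weights} remains valid with this factor included, and $\Phi_V(K)$ changes only if $K$ has a face on the floor.

Consider the tubes from $y$ down to a site $x$ of layer $1$. Their clusters avoid the floor, and their contours have one face on it. So those that fit in the slab keep at least a fraction $e^{-1}$ of their weight in $\Z^3$. When the contour of such a tube is present, $\sigma_y\ne\sigma'_y$, since its top cap lies on the boundary of the slab. Different contours give disjoint events, and all terms in~\eqref{eq:weights} are nonnegative. The tubes that do not fit have size at least $\log^2n$. By Observation~\ref{obs:two}, the sum in (b) is at least $cw_0u_{l-1}-\eps^{\log^2n}\ge ce^{-2\beta}\zeta^l$.

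(c) Part (a) gives $e^{-m}\le\zeta$. For the converse, \eqref{eq:graham} and reflection symmetry give
\[
\Cov^+(\sigma_0,\sigma_y)^2\le\Cov^+(\sigma_0,\sigma_{2ke_3})\le e^{-2mk}\qquad\text{whenever }|y_3|=k\,.
\]
Also $\Cov^+(\sigma_0,\sigma_y)\le\eps^{4|y|_\infty}$, as a contour has to enclose both sites. So $G(k)\le(4k+1)^2e^{-mk}+\eps^{8k}$ for $k\ge1$. On the other hand $G(k)\ge ce^{-2\beta}\zeta^{k+1}$, by (b) and Lemma~\ref{lem:cov}. Hence $\zeta\le e^{-m}$.
\end{proof}

\begin{corollary}\label{cor:gap}
For large $\beta$ we have $m=4\beta+O(e^{-\beta})$ and $m\ge\xi+\frac12e^{-2\beta}$.
\end{corollary}

\begin{proof}
The first claim follows from Lemmas~\ref{lem:renewal} and~\ref{lem:rate}(c). By Observation~\ref{obs:two}, $\Cov^+(\sigma_0,\sigma_{ke_3})$ is at most $4$ times the probability that an open path of minus spins of $\sigma$ joins $0$ to $ke_3$. Let $U$ be the nearest-neighbor minus cluster of $0$. By the Peierls estimate, the exterior boundary of $U$ has $5k$ or more faces with probability at most $\eps^{5k}$.

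Suppose that it has fewer, and that $ke_3\in U$. Each of the layers $1,\ldots,k$ contributes at least four faces, and at least six if it contains two sites of $U$. So at least $k/2$ of these layers contain a single site of $U$. The edge below each such site must be open. Therefore
\[
\Cov^+(\sigma_0,\sigma_{ke_3})\le4p^{k/2}e^{-(\xi+o(1))k}+4\eps^{5k}\,.
\]
The last term is negligible because $m\le4\beta+1$, and $-\log p\ge e^{-2\beta}$.
\end{proof}

\subsection{The influence of a free interface}

Let $\nu$ be the Ising measure in $\Lambda_n\times\Z$ whose boundary spins are plus in layers $\le0$ and minus in layers $\ge1$. Let $\nu^+$ have plus boundary spins everywhere, and let $Q_n$ be the ratio of the partition functions of $\nu$ and $\nu^+$. Take independent $\sigma\sim\nu^+$ and $\sigma'\sim\nu$.

Among the faces in the closed cylinder across which $\sigma$ or $\sigma'$ changes sign, one component $\Gamma_0=(\gamma,\gamma')$ is attached to the rim at height $\frac12$. It differs from a contour only in that $\gamma'$ has the rim as its boundary. Given $\Gamma_0$, the other components form the contour gas conditioned not to touch it. Decorating $\Gamma_0$ as in~\eqref{eq:weights} yields a random \emph{decorated interface} $\bJ$ with $\P(\bJ)=w(\bJ)/Q_n$. We take its clusters to be independent of everything else given $\Gamma_0$, and we continue $\gamma'$ outside the cylinder by the plane at height $\frac12$.

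We now recall Dobrushin's decomposition~\cite{Dob,HKZ} in the form that we need. Call $x\in\Z^2$ \emph{regular} if the only faces of $\bJ$ whose projections meet the unit square at $x$ are nine horizontal faces of $\gamma'$ at a common height, each occurring once. An \emph{aggregate} $A$ is a $*$-connected component of the irregular sites, together with the part of $\bJ$ above it, modulo vertical translations. Its size $\|A\|$ is the number of its faces, with multiplicity, in excess of one per column.

In each component of the complement of $A$, the sites $*$-adjacent to $A$ form a connected ring of regular sites, along which $\bJ$ has constant height. An aggregate can therefore be removed or inserted by translating vertically whatever lies in its holes. This gives a bijection between decorated interfaces and families of mutually non-adjacent aggregates. The actual height of an aggregate is determined by the aggregates that surround it. By (W2),
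\[
w(\bJ)=e^{-(\beta+\kappa)n^2}\prod_Aw(A)\,,\qquad0\le w(A)\le\eps^{\|A\|}\,.
\]
Since $\bJ$ is connected, so is its part above $A$ and the rings of $A$, and this part has $O(\|A\|)$ faces. Hence at most $C^s$ aggregates of size $s$ cover or surround a given site. The aggregates thus form a dilute hard-core gas, in which
\begin{equation}\label{eq:peierls}
\P(A_1,\ldots,A_r\text{ are present})\le\prod_iw(A_i)\qquad\text{for distinct }A_1,\ldots,A_r\,.
\end{equation}

Let $\cA_x$ be the set of aggregates of $\bJ$ that cover or surround the column of $x$, and let $\|\cA_x\|$ be their total size. By~\eqref{eq:peierls} we have $\E e^{(\beta-C)\|\cA_x\|}\le2$, so
\begin{equation}\label{eq:tail}
\P(\|\cA_x\|\ge s)\le\eps^s\qquad(s\ge1)\,.
\end{equation}
Aggregates away from the sides have translation invariant weights. The cluster expansion for this gas therefore gives a constant $\tau_0=\tau_0(\beta)$ with
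\begin{equation}\label{eq:Q}
|\log Q_n+\tau_0n^2|\le Cn\,.
\end{equation}

\begin{lemma}\label{lem:profile}
For all $k\ge0$,
\[
\sum_{x:\,x_3=-k}\big(\nu^+(\sigma_x)-\nu(\sigma_x)\big)\le Cn^2\zeta^{k+1}+n\,.
\]
\end{lemma}

\begin{proof}
By Observation~\ref{obs:two}, each summand equals $2\P(x\leftrightarrow\partial)$. This event requires $x$ to be \emph{exposed}, meaning that some path from $x$ to $\partial$ crosses no face of $\Gamma_0$. In the spin configuration defined by $\Gamma_0$ alone, exposed sites have spins $(+,-)$.

Let $v$ be a site in layer $z\le0$. We say that $\bJ$ \emph{has a finger at $v$} if some connected component of $\bJ\cap\{x_3\le z\}$, clusters included, meets the plane $\{x_3=z\}$ only in the four sides of $v$, and these occur once, in $\gamma'$. Capping this component gives a finger $F$ hanging from $v$. Replacing it by the lower half of the boundary of $v$ gives a decorated interface $\bJ_0$. We say that the finger \emph{holds} the sites that $F$ encloses. If it holds $x$, then as in~\eqref{eq:cut},
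\begin{equation}\label{eq:stub}
\P(\bJ)=\P(\bJ_0)\,w(F)/w_0\,,\qquad\P(x\leftrightarrow\partial\mid\bJ)\le\pi_{vx}(F)\,.
\end{equation}

\emph{Claim. Let $x$ be exposed and $x_3\le z\le0$. Then the aggregates of $\cA_x$ have at least four vertical faces in layer $z$. If they have exactly four, then $\bJ$ has a finger in layer $z$ that holds $x$.}

To prove the claim, remove all other aggregates and call the result $\bJ'$. This moves no member of $\cA_x$ and does not change the column of $x$. So an odd number of faces of $\gamma'$ still lie below $x$. The contour part of $\bJ'$ is connected to the rim, so it crosses layer $z$, in at least four faces.

Suppose there are exactly four, around a cube $v$. The part of $\bJ'$ below $\{x_3=z\}$, once capped, is then a decorated contour $F$ that encloses $x$. No regular site of $\bJ'$ has its face below layer $z$, for otherwise $\gamma'$ would surround a $3\times3$ block in that layer. Hence $F$ projects into a single aggregate. That aggregate and its rings occupy the same position in $\bJ$ as in $\bJ'$, so $F$ comes from a component of $\bJ\cap\{x_3\le z\}$ as well. A path from $x$ to $\partial$ that avoids $\Gamma_0$ must leave $F$ through $v$, so $v$ has spins $(+,-)$. The rest of layer $z$ has spins $(+,+)$ in $\bJ'$. The four faces therefore lie in $\gamma'$, which proves the claim.

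Now fix $x$ in layer $-k$. If $x$ is exposed and no finger holds it, then $\|\cA_x\|\ge5(k+1)$ by the claim. Otherwise take the highest finger that holds $x$, say at a site $v$ of layer $-j$. The site $v$ is exposed in $\bJ_0$. Moreover, no finger of $\bJ_0$ above layer $-j$ holds $v$. Such a finger would contain the sides of $v$, and since $F$ touches nothing else, reattaching $F$ would give a higher finger of $\bJ$ holding $x$. The claim, applied to $\bJ_0$ and $v$, thus gives $\|\cA_v\|\ge5j+4$ in $\bJ_0$. By~\eqref{eq:tail}, the possible $\bJ_0$ have total probability at most $\eps^{5j+4}$ for each $v$.

It remains to sum~\eqref{eq:stub} over $v$, $F$ and $x$. Fingers that do not touch the sides of the cylinder have the same weight as in $\Z^3$, so they contribute at most $n^2b_{k-j}$. A finger that touches the sides has size $s\ge6+4(k-j)$, and its shape admits $O(ns)$ such positions. By (W1), these fingers contribute at most $Cn\eps^{4(k-j)}$. Altogether the sum in the lemma is at most
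\[
2n^2\eps^{5(k+1)}+2\sum_{j=0}^k\eps^{5j+4}\big(n^2b_{k-j}+Cn\eps^{4(k-j)}\big)\le Cn^2\zeta^{k+1}+n\,.\qedhere
\]
\end{proof}

Let $\cL_k$ be the event that all spins of layer $k$ in the cylinder are plus.

\begin{corollary}\label{cor:floor}
For $k=h_n^*$ we have $\nu(\cL_{-k})\ge e^{-Cn}\nu^+(\cL_{-k})$ and $\nu^+(\cL_{-k}\mid\cL_0)\le e^{Cn}\nu^+(\cL_{-k})$.
\end{corollary}

\begin{proof}
Note that $n^2\zeta^{k+1}\le n$ by Lemma~\ref{lem:rate}(c). Order the sites of layer $-k$. Let $\nu_x$ and $\nu_x^+$ be the two measures conditioned on plus spins at the sites preceding $x$. If the same positive field is added to both measures at a site $y$, the derivative of $\nu^+(\sigma_x)-\nu(\sigma_x)$ in that field is the difference of the two covariances of $\sigma_x$ and $\sigma_y$. This is nonpositive by Lemma~\ref{lem:cov}. Hence
\[
\nu_x^+(\sigma_x)-\nu_x(\sigma_x)\le\nu^+(\sigma_x)-\nu(\sigma_x)\,.
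\]
The right side is at most $\eps^4$, by the claim above and~\eqref{eq:tail}. So $\nu_x(\sigma_x=1)\ge\frac12$, and
\[
\log\frac{\nu^+(\cL_{-k})}{\nu(\cL_{-k})}=\sum_x\log\frac{\nu_x^+(\sigma_x=1)}{\nu_x(\sigma_x=1)}\le\sum_x\big(\nu^+(\sigma_x)-\nu(\sigma_x)\big)\le Cn\,.
\]

For the second bound, order the sites of layer $0$ as well. For $x$ in layer $-k$ and $y$ in layer $0$, let $\nu_{xy}^+$ be $\nu^+$ conditioned on plus spins at the sites preceding $x$ and at those preceding $y$. Under this measure each spin is plus with probability at least $\frac12$. Telescoping and Lemma~\ref{lem:cov} give
\[
\log\frac{\nu^+(\cL_{-k}\mid\cL_0)}{\nu^+(\cL_{-k})}=\sum_{x,y}\log\frac{\nu^+_{xy}(\sigma_x=\sigma_y=1)}{\nu^+_{xy}(\sigma_x=1)\,\nu^+_{xy}(\sigma_y=1)}\le\sum_{x,y}\Cov^+(\sigma_x,\sigma_y)\le n^2G(k)\,.
\]
This is at most $Cn$ by Lemma~\ref{lem:rate}(a).
\end{proof}

\subsection{Proof of the upper bound}

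\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:upper}}}]
Let $k=h_n^*$, and translate $V_n$ down so that the floor is layer $-k$. Let $M$ be the number of columns containing a site above layer $0$ that is joined to layer $0$ by a $*$-path of plus spins. Then $M$ bounds the number of columns in the proposition. It is increasing and depends only on layers $\ge0$. By the FKG inequality and Corollary~\ref{cor:floor}, for every $t$,
\begin{equation}\label{eq:transfer}
\mu_n^1(M\ge t)\le\nu(M\ge t\mid\cL_{-k})\le\nu(M\ge t)\,\frac{\nu^+(\cL_{-k}\mid\cL_0)}{\nu(\cL_{-k})}\le e^{Cn}\,\nu(M\ge t)\,.
\end{equation}

To bound $M=M(\sigma')$ under $\nu$, let $X$ be the number of columns $x$ of the cylinder with $\cA_x\ne\emptyset$. Let $Y$ be the total size of the contours other than $\Gamma_0$ that cross layer $0$. If $\cA_x=\emptyset$, then a plus site of $\sigma'$ above layer $0$ in this column is enclosed by a contour. The outermost such contour encloses the whole plus $*$-cluster of that site, and it has a horizontal face in this column. Hence $M\le X+Y$.

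An aggregate of size $s$ covers or surrounds at most $C\min(s^2,ns)$ columns of the cylinder. With $a=c\beta$ for a small absolute constant $c$, \eqref{eq:peierls} gives
\[
\E e^{aX/n}\le\exp\Big(n^2\sum_{s\ge1}\eps^s\,\frac{Cas^2}n\,e^{Cas}\Big)\le e^{n/2}\,.
\]
Given $\bJ$, the other contours satisfy the analogue of~\eqref{eq:peierls}, so the same computation gives $\E[e^{aY/n}\mid\bJ]\le e^{n/2}$. Thus $\nu(M\ge t)\le e^{n-c\beta t/n}$. Take $t=C'n^2/\beta$ in~\eqref{eq:transfer}, with $C'$ a large absolute constant.
\end{proof}

\section{Lower bound}

Let $E_k$ be the event that at least $n^2/\beta$ columns contain a site of $\cV^-$ in layers $1,\ldots,k$. This event is decreasing. We first prove the following bound, and then deduce the three theorems.

\begin{prop}\label{prop:lower}
For large $\beta$ and $1\le k\le\log n-1$,
\[
\mu_n^1(E_k)\le\exp\big(4\beta n-ce^{-2\beta}e^{-mk}n^2\big)\,.
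\]
\end{prop}

The proof strengthens the wall continuously until the first layer is frozen. This only translates the system by one layer, so its total cost is of the order of the perimeter. We show that a low interface would make it cost much more.

For a nonempty decreasing event $E$, define
\[
\delta_x=\delta_x(E,\eta)=\mu_n^{\eta,+}(\sigma_x)-\mu_n^\eta(\sigma_x\mid E)\,,\qquad S(E,\eta)=\sum_{x:\,x_3=1}\delta_x\,.
\]
By the FKG inequality $\mu_n^\eta(\cdot\mid E)\preceq\mu_n^{\eta,+}$, so $\delta_x\ge0$. Differentiating in~\eqref{eq:measure} gives
\[
\frac{d}{d\eta}\log\big(R_n(\eta)\,\mu_n^\eta(E)\big)=-\frac\beta2\,S(E,\eta)\,.
\]
In particular $R_n$ is nonincreasing, and for $0\le\eta_0<\eta_1\le\infty$,
\begin{equation}\label{eq:interp}
\mu_n^{\eta_1}(E)\le\frac{R_n(\eta_0)}{R_n(\eta_1)}\exp\Big(-\frac\beta2\int_{\eta_0}^{\eta_1}S(E,\eta)\,d\eta\Big)\,.
\end{equation}
At $\eta=\infty$ the first layer is plus, and it disagrees with the sides along $4n$ edges. Thus
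\begin{equation}\label{eq:shift}
\mu_n^\infty\text{ is }\mu_n^1\text{ translated up by one layer,}\qquad R_n(1)/R_n(\infty)=e^{4\beta n}\,.
\end{equation}
These facts hold for all $\beta$ and $d$, with $2(d-1)n^{d-2}$ in place of $4n$.

\begin{lemma}\label{lem:harnack}
Let $E$ be a nonempty decreasing event.
\begin{enumerate}
\item[(a)] For all $\beta$, $d$, $\eta$ and all $x,y\in V_n$, we have $\delta_x\ge\Cov_{\mu_n^{\eta,+}}(\sigma_x,\sigma_y)\,\delta_y$.
\item[(b)] For $d=3$, large $\beta$, $0\le\eta\le1+1/\beta$ and $1\le j\le\log n$,
\[
S(E,\eta)\ge c\beta e^{-2\beta}\zeta^{j-1}\sum_{y\text{ inner},\ y_3=j}\delta_y\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\phi(s)=\mu_n^{\eta,+}(\sigma_x\mid\sigma_y=s)$. This is an affine function of $s=\pm1$, with slope $\Cov(\sigma_x,\sigma_y)/\Var(\sigma_y)\ge\Cov(\sigma_x,\sigma_y)$. Given $\sigma_y=s$, the FKG inequality gives $\mu_n^\eta(\sigma_x\mid\sigma_y=s,E)\le\phi(s)$. Therefore $\delta_x\ge\mu_n^{\eta,+}(\phi(\sigma_y))-\mu_n^\eta(\phi(\sigma_y)\mid E)$, which is the slope times $\delta_y$.

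(b) The case $j=1$ is trivial, so let $l=j-1\ge1$. For $\omega\in[-1,1]^{\Lambda_n}$, let $\phi_x(\omega)$ be the mean of $\sigma_x$ in the slab of layers $1,\ldots,l$, with plus sides, wall $\eta$, and boundary values $\omega$ in layer $j$. Couple the restrictions of $\mu_n^{\eta,+}$ and $\mu_n^\eta(\cdot\mid E)$ to layer $j$ as $\omega\ge\omega'$. The Markov property and the FKG inequality give $\delta_x\ge\E[\phi_x(\omega)-\phi_x(\omega')]$. By Lemma~\ref{lem:cov}, at every point of $[-1,1]^{\Lambda_n}$,
\[
\frac{\partial\phi_x}{\partial\omega_y}\ge\frac\beta2\Cov_l^\eta(\sigma_x,\sigma_{y-e_3})\,.
\]
Integrating from $\omega'$ to $\omega$ gives $\delta_x\ge\frac\beta2\sum_{y:\,y_3=j}\Cov_l^\eta(\sigma_x,\sigma_{y-e_3})\,\delta_y$. Now sum over $x$ in layer $1$ and apply Lemma~\ref{lem:rate}(b).
\end{proof}

\begin{lemma}\label{lem:deficit}
For large $\beta$, $0\le\eta\le1+1/\beta$ and $1\le k\le\log n$, we have $S(E_k,\eta)\ge ce^{-2\beta}\zeta^{k-1}n^2$.
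\end{lemma}

\begin{proof}
Couple $\sigma\sim\mu_n^\eta(\cdot\mid E_k)$ and $\sigma^+\sim\mu_n^{\eta,+}$ so that $\sigma\le\sigma^+$. They differ at a site $z$ with probability $\delta_z/2$. Let $y$ be a site of layer $k-i$ at distance at least $2\log^2n$ from the sides, and let $r=\lfloor i/2\rfloor$. If $y\in\cV^-(\sigma)$, then either $\sigma\ne\sigma^+$ somewhere within distance $r$ of $y$, or $\sigma^+$ has a minus $*$-path from $y$ to distance $r$.

The second alternative has probability at most $e^{-c\beta(r+1)}$ by the Peierls argument. That argument applies for every $\eta\ge0$, because at most half of the boundary of a finite set of cubes lies on the floor. Hence
\[
\P(y\in\cV^-)\le\sum_{z:\,|z-y|_\infty\le r}\delta_z+e^{-c\beta(r+1)}\,.
\]
The sites $z$ here are inner, and they lie in layers at most $k-i/2$. Sum over $y$ and over $0\le i<k$, and apply Lemma~\ref{lem:harnack}(b) to each layer. Since $E_k$ holds for $\sigma$,
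\[
\frac{n^2}\beta-O(n\log^2n)\le\frac{Ce^{2\beta}}\beta\,S(E_k,\eta)\sum_{i\ge0}(i+1)^3\zeta^{1-k+i/2}+Ce^{-c\beta}n^2\,.
\]
The sum over $i$ is at most $C\zeta^{1-k}$, and the lemma follows.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:lower}}}]
By~\eqref{eq:shift}, $\mu_n^1(E_k)=\mu_n^\infty(E_{k+1})$. Apply~\eqref{eq:interp} with $\eta_0=1$ and $\eta_1=\infty$. Bound the integral over $[1,1+1/\beta]$ from below using Lemma~\ref{lem:deficit}, and recall that $\zeta=e^{-m}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}}}]
The claims about $m$ are Corollary~\ref{cor:gap}. For $k=h_n^*-1$ we have $e^{-mk}n\ge e^m\ge ce^{4\beta}$, so Proposition~\ref{prop:lower} gives $\mu_n^1(E_k)\le e^{-n}$. Combine this with Proposition~\ref{prop:upper}. With probability at least $1-2e^{-n}$, all but $\frac C\beta n^2$ columns contain no site of $\cV^+$ above layer $h_n^*$ and no site of $\cV^-$ below it.

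By~\eqref{eq:sandwich}, every horizontal face of $\cI$ in such a column has plus below it and minus above it, and its height is $h_n^*\pm\frac12$. The two heights cannot both occur, and $\cI$ has at least one horizontal face in every column. So $\hgt(x)\in\{h_n^*-1,h_n^*\}$.
\end{proof}

\begin{remark}\label{rem:cube}
Truncate $V_n$ at height $N$ with minus spins on top, and write $R_{n,N}$ for the corresponding ratio. The upper bound carries over by monotonicity. For the lower bound, the ratio in~\eqref{eq:shift} becomes $e^{4\beta n}R_{n,N}(1)/R_{n,N-1}(1)$. Since $e^{-\beta n^2}\le R_{n,N}(1)\le1$, this is at most $e^{6\beta n}$ for some $N\in(n/2,n]$. So Proposition~\ref{prop:lower} holds at height $N-1$ with $6\beta n$ in place of $4\beta n$. By monotonicity it then holds at height $n$.
\end{remark}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:wet}}}]
The upper bound follows from Proposition~\ref{prop:upper} and~\eqref{eq:sandwich}, as $\mu_n^\eta\preceq\mu_n^1$. For the lower bound we first show that
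\begin{equation}\label{eq:Rgap}
\log R_n(\eta_w)-\log R_n(1)\le C\beta n\log n\,.
\end{equation}

Divide a much larger base $\Lambda_N$ into copies of $\Lambda_n$ separated by single rows of columns, and call the union of these columns $W$. By spin flip and the FKG inequality, $\mu_N^{\eta_w}(\sigma\equiv-1\text{ on }W)\le\mu_N^{\eta_w,+}(\sigma\equiv1\text{ on }W)$ in every truncated cylinder. So freezing $W$, to minus in the numerator of $R_N$ and to plus in the denominator, can only decrease $R_N(\eta_w)$. The frozen ratio factorizes over the copies, up to a factor $e^{-\beta\eta_w}$ for each column of $W$. Letting $N\to\infty$ and using $\tau(\eta_w)=\tau(1)$, we get
\[
\log R_n(\eta_w)\le-\tau(1)n^2+C\beta n\,.
\]

Next, $Q_n\,\nu(\cL_{-k})/\nu^+(\cL_{-k})$ is the ratio that defines $R_n(1)$, except that the sides of the first $k$ layers are plus. Hence the two differ by a factor of at most $e^{4\beta nk}$. Taking $k=0$ gives $R_n(1)\le Q_n$, so $\tau(1)\ge\tau_0$. Taking $k=h_n^*$ and using~\eqref{eq:Q} and Corollary~\ref{cor:floor} gives $\log R_n(1)\ge-\tau_0n^2-C\beta n\log n$. This proves~\eqref{eq:Rgap}.

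Now let $k=h_n^*-\lfloor\log\log n\rfloor$, so that $\zeta^{k-1}n\ge(\log n)^m$. By~\eqref{eq:interp}, Lemma~\ref{lem:deficit} and $R_n(\eta)\ge R_n(1)$,
\[
\mu_n^\eta(E_k)\le\exp\big(C\beta n\log n-c(\eta-\eta_w)e^{-2\beta}n(\log n)^m\big)\,.
\]
This tends to $0$ because $m>1$, and~\eqref{eq:sandwich} completes the proof.
\end{proof}

\begin{remark}
The range in Theorem~\ref{thm:wet} is not empty. At $\eta=1$, make the sides of layer $1$ plus, which changes $R_n(1)$ by a factor of at most $e^{4\beta n}$, and sum out that layer. The result is a weight $H$ on the configurations of layer $2$. Changing one spin from minus to plus multiplies $H$ by at most $e^{\beta\eta'}:=(1+e^{-6\beta})/(e^{-\beta}+e^{-5\beta})$, and $\eta'<1$. Replacing $H$ by a wall of strength $\eta'$ is therefore an increasing tilt. By monotonicity $R_n(\eta')\le e^{4\beta n}R_n(1)$, so $\eta_w\le\eta'$.
\end{remark}

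\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:all}}}]
In this proof constants may depend on $d$, $\beta$ and $\theta$. Choose $L$ such that $\Cov^+(\sigma_0,\sigma_{Le_d})\ge2e^{-(1+\theta)mL}$. Then choose $r>L$ such that the same covariance, in the box of radius $r$ with plus boundary conditions, is at least $e^{-(1+\theta)mL}$.

Let $1\le\eta\le2$. By Lemma~\ref{lem:cov}, under $\mu_n^{\eta,+}$ the covariance of $\sigma_x$ and $\sigma_{x+Le_d}$ is at least $e^{-(1+\theta)mL}$ whenever $x$ is farther than $r+1$ from the sides and the floor. The covariance of any two neighbors is at least $c$. Apply Lemma~\ref{lem:harnack}(a) repeatedly along a column, with steps of length $L$ and a bounded number of unit steps. For every nonempty decreasing $E$, and every $x$ in layer $1$ farther than $r+1$ from the sides, we get
\[
\delta_x\ge c\,e^{-(1+\theta)mk}\,\delta_{x+ke_d}\,.
\]

Fix $k\le(1-\theta)m^{-1}\log n$, and let $E$ be the event that layer $k+1$ has average magnetization below $s_\beta-\theta$. Since $\mu_n^{\eta,+}(\sigma_y)\ge s_\beta$ for $\eta\ge1$, the sum of $\delta_y$ over that layer is at least $\theta n^{d-1}$. The columns near the sides account for $O(n^{d-2})$ of this sum. Hence $S(E,\eta)\ge cn^{d-2+\theta^2}$ for $1\le\eta\le2$. By~\eqref{eq:interp} and~\eqref{eq:shift}, under $\mu_n^1$ layer $k$ has average magnetization below $s_\beta-\theta$ with probability at most $\exp(Cn^{d-2}-cn^{d-2+\theta^2})$. A union bound over $k$ concludes the proof.
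\end{proof}

\end{document}
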